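\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\MM}{\mathbb M}
\newcommand{\B}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tmax}{\otimes_{\max}}
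\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\title[Maximal tensor products and the Baum--Connes conjecture]{Quasidiagonal maximal tensor products and the Baum--Connes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We characterize the separable unital $C^*$-algebras $A$ for which
$A\tmax B$ is quasidiagonal whenever $B$ is. For the full $C^*$-algebra of
an exact residually finite group $G$, the condition is that no nonzero
projection in $C^*(G)\otimes\B(\ell^2)$ vanishes in the regular
representation. We then prove that this condition implies the Baum--Connes
conjecture with coefficients. More generally, a countable group satisfies
that conjecture, for both full and reduced crossed products, unless some
projection in $C^*(G)\otimes\B(\ell^2)$ survives in the trivial
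representation and vanishes in every mixing representation. A separation
argument produces either such a projection or a deformation. Large
symmetric powers convert the deformation into a factorization through a
proper algebra.
\end{abstract}
\maketitle

\section{Introduction}

Brown asked whether the maximal tensor product of two quasidiagonal
$C^*$-algebras is quasidiagonal \cite[Question~7.6]{BrownSurvey}. Homotopy
arguments give a positive answer for certain factors, while Moradi
\cite{Moradi} has used a Kazhdan projection to give a negative answer in
general. This paper determines the factors for which the answer is always
positive. It also shows that, for exact groups, a positive answer has a
consequence of a different kind: the Baum--Connes conjecture with
coefficients.

Put $\BB=\B(\ell^2)$ and $\MM=\prod_nM_n$, and write $\otimes$ for the
minimal tensor product. A $*$-homomorphism $\theta$ defined on $D$
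\emph{annihilates} $p\in D\otimes\BB$ if $(\theta\otimes\id)(p)=0$.

\begin{theorem}\label{thm:main}
For a separable unital $C^*$-algebra $A$, the algebra $A\tmax B$ is
quasidiagonal for every quasidiagonal $B$ if and only if both of the
following hold.
\begin{enumerate}
\item[(a)] $A\tmax\MM$ is quasidiagonal.
\item[(b)] For every separable unital $C^*$-subalgebra $C\subset\BB$, the
map $A\tmax C\to A\tmax\BB$ annihilates no nonzero projection of
$(A\tmax C)\otimes\BB$.
\end{enumerate}
If $A$ has the local lifting property, these conditions say that $A$ is
quasidiagonal and that none of the maps $A\tmax C\to A\otimes C$
annihilates a nonzero projection.
\end{theorem}

For groups, a single quotient map decides the question. The next theorem
applies in particular to all finitely generated linear groups, which are
residually finite and exact \cite{GHW}.

\begin{theorem}\label{thm:groups}
Let $G$ be a countable exact group, and suppose that $G$ is residually
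finite or that $C^*(G)$ is quasidiagonal. The following are equivalent.
\begin{enumerate}
\item[(i)] $C^*(G)\tmax B$ is quasidiagonal for every quasidiagonal $B$.
\item[(ii)] The regular representation annihilates no nonzero projection
of $C^*(G)\otimes\BB$.
\end{enumerate}
When they hold, $G$ satisfies the Baum--Connes conjecture with
coefficients.
\end{theorem}

The last assertion comes from a result with no exactness or approximation
hypothesis. A unitary representation is \emph{mixing} if all its matrix
coefficients vanish at infinity.

\begin{theorem}\label{thm:BC}
Every countable group $G$ has at least one of the following properties.
\begin{enumerate}
\item For every separable $G$-$C^*$-algebra $B$, both maps
\[
K_*^{\mathrm{top}}(G;B)\longrightarrow K_*(B\rtimes_{\max}G)
\longrightarrow K_*(B\rtimes_rG)
\]
are isomorphisms.
\item There is a projection in $C^*(G)\otimes\BB$ that is annihilated by
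every mixing representation but not by the trivial representation.
\end{enumerate}
\end{theorem}

The common ingredient is a \emph{ladder}: a finite sequence of completely
positive maps, each an approximate dilation of its predecessor, that ends
in a prescribed class of representations. We prove that if some
finite-dimensional map starts no ladder, then the class annihilates a
nonzero projection. When ladders exist, they transport quasidiagonality
from a quotient back to the algebra. When a projection exists, we place it
in a mapping cone and show that it prevents quasidiagonality.

For Theorem~\ref{thm:BC}, we start a ladder at the trivial representation.
It deforms the unit class to an almost equivariant Fredholm operator with
kernel in a mixing representation. The cokernel is uncontrolled, but it is
odd and finite dimensional. It can therefore occupy only boundedly many
factors of a graded symmetric power. Large symmetric powers concentrate
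on the mixing part, where they generate a proper algebra. The decisive
estimate is that the equivariance error does not grow with the power.

Groups are discrete, and representations of unital algebras are unital.
We abbreviate unital completely positive to u.c.p. A $C^*$-algebra is
called quasidiagonal if all its separable subalgebras are. Standard facts
about quasidiagonality and tensor products are taken from \cite{BO}. The
facts about assembly maps that we use are stated in
Section~\ref{sec:assembly}.

\subsection{The known cases of the tensor-product question}

Brown and Ozawa proved that $C^*(\mathbb F_d)\tmax C^*(\mathbb F_d)$ is
quasidiagonal \cite[Proposition~7.4.5]{BO}; see also \cite{OzawaT}.
Atkinson extended their argument to right-angled Artin groups
\cite{Atkinson}. Both proofs contract the generating unitaries to the
identity. Moradi's counterexample \cite{Moradi} makes a Kazhdan projection
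equivalent to a proper subprojection. Ozawa's proof that the hyperfinite
$\mathrm{II}_1$ factor is not quasidiagonal \cite{OzawaR} also rests on a
Kazhdan projection in a tensor product.

In Theorem~\ref{thm:main} the projection is arbitrary. It need not come
from a subgroup with property~$(T)$, and it need not be infinite. On the
positive side, Theorem~\ref{thm:groups} covers the examples above as well
as groups such as lattices in $\mathrm{SU}(n,1)$; see
Remark~\ref{rem:examples}.

\subsection{Homotopies and the absence of projections}

Voiculescu proved that quasidiagonality is a homotopy invariant
\cite{Voiculescu}. Section~\ref{sec:ladders} adapts his tridiagonal
construction. Dadarlat and Pennig studied the related notion of
connectivity \cite{DP}. The closest antecedent of
Section~\ref{sec:projection} is Gabe's theorem that a separable exact
algebra is AF embeddable if its primitive ideal space has no nonempty
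compact open subset \cite[Corollary~B]{Gabe}. We need a statement relative
to a quotient, and we cannot assume exactness, which usually fails for
full group algebras. Our argument uses a quantitative form of
Effros--Winkler separation \cite{EW} and the scaling elements of Blackadar
and Cuntz \cite{BC}.

\subsection{Kazhdan projections and the assembly map}

Higson and Kasparov proved conclusion~(1) of Theorem~\ref{thm:BC} for
groups with the Haagerup property \cite{HK}. For an infinite group with
property~$(T)$ that conclusion fails because of the Kazhdan projection,
although reduced assembly may still be bijective \cite{Lafforgue}. Related
projections underlie the counterexamples with coefficients of Higson,
Lafforgue and Skandalis \cite{HLS}, and were studied for groupoids in
\cite{DW}. A counterexample without coefficients has recently been
announced \cite{OpenAI}. These arguments pass from a projection to a
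failure of assembly. Theorem~\ref{thm:BC} goes in the opposite direction,
and it contains the Higson--Kasparov isomorphism theorem for discrete
groups.

Factoring the identity through a proper algebra is the Dirac--dual Dirac
method \cite{GHT,HK}; compare also Nishikawa's version \cite{Nishikawa}.
Symmetric powers of complexes go back to Atiyah \cite{Atiyah}, and the
asymptotic commutativity of averages over tensor factors is familiar from
mean-field theory \cite{RW}.

\section{Ladders of completely positive maps}\label{sec:ladders}

In this section and the next, $D$ is a separable unital $C^*$-algebra and
$\cN$ is a nonempty class of representations of $D$ on nonzero separable
Hilbert spaces, closed under finite direct sums. The letter $S$ denotes a
finite set of unitaries in $D$ with $1\in S=S^*$, and $0<\varepsilon<1$.

\begin{definition}
For u.c.p.\ maps $\varphi:D\to\B(X)$ and $\psi:D\to\B(Y)$, write
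$\varphi\prec\psi$ if there is an isometry $V:X\to Y$ such that
\begin{equation}\label{eq:step}
\norm{V^*\psi(u)V-\varphi(u)}\le\varepsilon,
\qquad
\norm{V^*(1-\psi(u)^*\psi(u))V}\le\varepsilon
\qquad(u\in S).
\end{equation}
An \emph{$(S,\varepsilon)$-ladder} is a sequence
$\varphi_0\prec\dots\prec\varphi_n$, with $n\ge1$, in which
$\varphi_n\in\cN$ and the other maps act on finite-dimensional spaces.
A map is \emph{movable} if it is the first term of such a ladder.
\end{definition}

No bound is placed on the length of a ladder.

\begin{lemma}\label{lem:basic}
Finite-dimensional compressions of members of $\cN$ are movable. Every
ladder can be lengthened by one step without changing its endpoints.
Compressions and finite direct sums of movable maps are movable.
\end{lemma}

\begin{proof}
The assertions about compressions are immediate from \eqref{eq:step}. If
a ladder ends with $\varphi\prec\nu$, insert the compression of $\nu$ to
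the span of $\nu(S)VX$. Two ladders can therefore be given the same length
and added term by term.
\end{proof}

\begin{proposition}\label{prop:path}
For every finite set $F\subset D$ and every $\delta>0$, there are $S$ and
$\varepsilon$ with the following property. If $\varphi:D\to\B(X)$ is
movable, then there are a representation $\pi=\pi'\oplus\nu$ on a
separable space $H$, with $\nu\in\cN$, a norm-continuous path of
projections $(P_t)_{0\le t\le1}$ on $H$, and an isometry $V:X\to P_0H$
such that
\[
\norm{[P_t,\pi(a)]}\le\delta,
\qquad
\norm{V^*\pi(a)V-\varphi(a)}\le\delta
\qquad(a\in F).
\]
Moreover, $P_1$ is the projection $e$ onto the summand $\nu$, and every
$P_t-e$ has finite rank.
\end{proposition}

\begin{proof}
Choose $S$ whose span contains $F$. It suffices to make the errors on $S$
arbitrarily small. Fix an integer $L$ and put
$\gamma=((2L+1)\varepsilon)^{1/2}$. Take a ladder from $\varphi$ to $\nu$
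of length $n=JL$, and regard its spaces as nested:
$X=X_0\subset\dots\subset X_n=H_\nu$. Let $\pi_l$ be a separable
Stinespring dilation of $\varphi_l$. For $l\ge n$ take $X_l=H_\nu$ and
$\pi_l=\varphi_l=\nu$. Then
\begin{equation}\label{eq:local}
\norm{(\pi_m(u)-\varphi_{l+1}(u))|_{X_l}}\le\gamma
\qquad(u\in S,\ l<m\le l+L+1).
\end{equation}
Indeed, for a unit vector $\xi\in X_l$, condition \eqref{eq:step} gives
$\norm{\varphi_{l+1}(u)\xi}^2\ge1-\varepsilon$ and
\[
\re\langle\pi_m(u)\xi,\varphi_{l+1}(u)\xi\rangle
\ge\norm{\varphi_{l+1}(u)\xi}^2-L\varepsilon.
\]

Let $E_l$ project $H_\nu$ onto $X_l$, and put
\[
e_j=\frac1L\sum_{l=jL}^{(j+1)L-1}E_l,
\qquad
\rho_j=\pi_{(j+1)L}
\qquad(0\le j\le J).
\]
Write $K_j$ for the space of $\rho_j$. We have $e_{j+1}e_j=e_j$ and
$e_J=1$, and $e_j$ has finite rank for $j<J$.

Fix $j<J$ and $u\in S$, and put $T=\varphi_{(j+1)L}(u)$. Decompose
$X_{(j+1)L}$ into $X_{jL}$ and the $L$ subsequent differences
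$X_l\ominus X_{l-1}$. By \eqref{eq:local} for $u$ and $u^*$, every block
of $T$ outside the three central diagonals has norm at most $\gamma$. The
operator $e_j$ is scalar on each summand, and consecutive scalars differ
by $1/L$. Hence $\norm{[T,e_j]}\le2/L+(L+1)^2\gamma$. For
$i,i'\in\{j,j+1\}$, regard $e_j$ as an operator from $K_i$ to $K_{i'}$
through their common subspace $X_{(j+1)L}$. Another application of
\eqref{eq:local} gives
\begin{equation}\label{eq:intertwine}
\norm{\rho_{i'}(u)e_j-e_j\rho_i(u)}\le2/L+((L+1)^2+2)\gamma.
\end{equation}

Let $\pi=\bigoplus_{j=0}^J\rho_j$, whose last summand is $\nu$. With
$e_{-1}=0$, the column $W=((e_j-e_{j-1})^{1/2})_j$ is an isometry from
$H_\nu$ to $\bigoplus_jK_j$. The projection $P_0=WW^*$ is tridiagonal,
with diagonal entries $e_j-e_{j-1}$ and adjacent entries
$(e_j-e_j^2)^{1/2}$. Obtain $P_t$ by scaling $e_0$ linearly to zero, then
$e_1$, and so on through $e_{J-1}$. The same formulas hold throughout.
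Thus $P_t-e$ has finite rank and $P_1=e$.

The norm of a tridiagonal operator is at most three times the largest
norm of an entry. By \eqref{eq:intertwine} and polynomial approximation of
$(s-s^2)^{1/2}$, the commutators $[P_t,\pi(u)]$ are therefore as small as
desired, independently of $J$, if we choose first $L$ large and then
$\varepsilon$ small. Finally, let $V$ be the inclusion $X_0\subset K_0$.
Its range lies in $P_0H$ because $e_0$ is the identity on $X_0$, and
$\norm{V^*\pi(u)V-\varphi(u)}\le L\varepsilon$.
\end{proof}

\section{The projection obstructing a ladder}\label{sec:projection}

Fix $S$ and $\varepsilon$, let $E$ be the span of $S$, and put
\[
\beta=\varepsilon/8,\qquad
\eta=\frac{\beta}{13(|S|+1)},\qquad
\kappa=\eta\beta^2.
\]
A \emph{test} is a self-adjoint contraction $x\in E\otimes M_k$, for some
$k$, such that $(\psi\otimes\id)(x)\ge0$ for every movable $\psi$. The
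point of the next lemma is that $\eta$ does not depend on the matrix size.

\begin{lemma}\label{lem:separation}
Let $\varphi:D\to M_n$ be u.c.p.\ and suppose that
$(\varphi\otimes\id)(x)\ge-2\eta$ for every test $x$. Then some movable
$\psi:D\to M_n$ satisfies $\norm{\psi(u)-\varphi(u)}<\beta$ for all
$u\in S$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ consist of the maps $c^*\psi(\cdot)c$ into $M_n$, where
$\psi$ is movable and $c$ is a rectangular matrix. By
Lemma~\ref{lem:basic}, it is a convex cone whose unital members are the
movable maps. It contains $\omega(\cdot)a$ for every $a\ge0$, where
$\omega$ is a fixed vector state of a member of $\cN$.

Suppose that the conclusion fails. Separation gives $b_u\in M_n$ with
$\sum_u\norm{b_u}_1=1$ such that the functional
$\ell(\theta)=\re\sum_u\Tr(b_u\theta(u))$ satisfies
\[
m:=\sup\{\ell(\psi):\psi:D\to M_n\text{ movable}\}\le\ell(\varphi)-\beta.
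\]
The function
$a\mapsto\sup\{\ell(\theta):\theta\in\mathcal C,\ \theta(1)=a\}$ is
finite, concave and positively homogeneous on the positive matrices. A
supporting functional at $1$ is given by a self-adjoint $y$ with
\begin{equation}\label{eq:support}
\Tr y=m,\qquad
\ell(\theta)\le\Tr(y\theta(1))\quad(\theta\in\mathcal C).
\end{equation}
Taking $\theta=\omega(\cdot)a$ shows that
$y\ge\re\sum_u\omega(u)b_u$. The right side has trace norm at most one,
and $|m|\le1$, so $\norm y_1\le3$. Put
\[
\varrho=|y|+\sum_u(|b_u|+|b_u^*|)+\frac1n,\qquad r=\varrho^{-1/2},
\qquad
x=1\otimes(ryr)^{\mathsf T}-\re\sum_uu\otimes(rb_ur)^{\mathsf T}.
\]
Then $\Tr\varrho\le6$. Polar decomposition shows that $ryr$ and the
$rb_ur$ are contractions, so $\norm x\le|S|+1$.

For a u.c.p.\ map $\psi:D\to\B(X)$ and an operator $c:\C^n\to X$, let
$\Omega_c=\sum_ic\delta_i\otimes\delta_i$ and
$\theta=(cr)^*\psi(\cdot)cr$. Direct expansion gives
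\[
\langle(\psi\otimes\id)(x)\Omega_c,\Omega_c\rangle
=\Tr(y\theta(1))-\ell(\theta).
\]
By \eqref{eq:support}, $x/(|S|+1)$ is a test. For $\psi=\varphi$ and
$c=\varrho^{1/2}$, however, the displayed number is at most $-\beta$,
while $\norm{\Omega_c}^2\le6$. This contradicts the hypothesis.
\end{proof}

Choose a sequence of tests $x_j\in E\otimes M_{k_j}$ that is dense among
the tests of each size and in which every term occurs infinitely often.

\begin{lemma}\label{lem:closure}
Let $\pi$ be a representation of $D$ on $H$, and let $X\subset H$ be
finite dimensional. Define $R:X^S\to H$ by
$R((\xi_u))=\sum_u\pi(u)\xi_u$. If
\begin{equation}\label{eq:closure}
(R\otimes1)^*\bigl((\pi\otimes\id)(x_j)+\eta\bigr)(R\otimes1)+\kappa\ge0
\qquad\text{for all }j,
\end{equation}
then the compression $\varphi$ of $\pi$ to $X$ is movable.
\end{lemma}

\begin{proof}
Let $Y$ be the spectral subspace of $RR^*$ for $(\beta^2,\infty)$, and let
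$\varphi'$ be the compression of $\pi$ to $Y$. A unit vector in
$Y\otimes\C^{k_j}$ has a preimage under $R\otimes1$ of norm at most
$1/\beta$. Hence $(\varphi'\otimes\id)(x_j)\ge-2\eta$ for all $j$.
Lemma~\ref{lem:separation} gives a movable $\psi$ within $\beta$ of
$\varphi'$ on $S$.

For each $u\in S$, the component of $\pi(u)|_X$ orthogonal to $Y$ has norm
at most $\beta$. Taking $u=1$ and using polar decomposition, we obtain an
isometry $V:X\to Y$ within $2\beta$ of the inclusion $X\subset H$. It
follows that $\norm{\psi(u)V-\pi(u)|_X}\le4\beta$. The two norms in
\eqref{eq:step} are then at most $6\beta$ and $8\beta$, so
$\varphi\prec\psi$.
\end{proof}

\begin{proposition}\label{prop:alternative}
If some u.c.p.\ map from $D$ to a matrix algebra is not movable, then a
nonzero projection of $D\otimes\BB$ is annihilated by every member of
$\cN$.
\end{proposition}

\begin{proof}
Let $\mathcal C_k\subset D\otimes M_k$ be the convex cone generated by the
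positive elements and the elements
\begin{equation}\label{eq:generators}
c^*(x_j+\eta)c+\kappa\,1\otimes\sum_uc_u^*c_u,
\qquad c=\sum_{u\in S}u\otimes c_u,\quad c_u\in M_{k_j,k}.
\end{equation}
Every test $x$ of size $k$ lies in the closure of $\mathcal C_k$.
Otherwise, a self-adjoint functional $f$ is nonnegative on $\mathcal C_k$
and negative at $x$. Being positive, $f$ is the vector functional of some
$\Omega\in H\otimes\C^k$ in a representation $\pi\otimes\id$. Let $X$ be
the span of the components of $\Omega$. Every vector in
$X\otimes\C^{k_j}$ has the form $(1\otimes c_u)\Omega$, so nonnegativity
of $f$ on \eqref{eq:generators} is precisely \eqref{eq:closure}. The
compression of $\pi$ to $X$ is therefore movable, which gives
$f(x)\ge0$, a contradiction.

Put $\delta=\eta/6$. For each $i$, the element $x_i+\delta$ now dominates
a finite sum of terms \eqref{eq:generators}. Tests are positive in every
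representation from $\cN$. Evaluating in one such representation shows
that the sum of all the matrices $c_u^*c_u$ occurring for this $i$ is at
most $2/\kappa$. Since tests are repeated infinitely often, we may use a
different index $j$ for each term, as $i$ also varies. The coefficients
$c$ then assemble to a bounded operator $Z\in E\otimes\BB$, and
$Y=-\bigoplus_jx_j\in E\otimes\BB$ satisfies
\begin{equation}\label{eq:gap}
Y-\delta\le Z^*(Y-6\delta)Z.
\end{equation}
Every $\nu\in\cN$ satisfies $(\nu\otimes\id)(Y)\le0$. On the other hand,
$Y\not\le6\delta$. Otherwise \eqref{eq:closure} would always hold, and
every u.c.p.\ map into a matrix algebra would be movable.

If the spectrum of $Y$ misses $(4\delta,6\delta)$, its spectral projection
for $[5\delta,\infty)$ has the required properties. Suppose that the
spectrum meets this interval. By \eqref{eq:gap}, $(Y-\delta)_+$ is Cuntz
subequivalent to $b=(Y-6\delta)_+$. Hence $(Y-2\delta)_+=r^*br$ for some
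$r\in D\otimes\BB$ \cite[Proposition~2.4]{Rordam}. Choose a continuous
$g:\mathbb R\to[0,1]$ equal to zero on $(-\infty,3\delta]$ and to one on
$[4\delta,\infty)$. Put $g_1(s)=g(s)(s-2\delta)^{-1/2}$, extended by zero,
and $v=b^{1/2}rg_1(Y)$. Then $v^*v=g(Y)^2$ and $g(Y)v=v$, so
\[
w=v+(1-g(Y)^2)^{1/2}
\]
is an isometry. If $h$ is supported in $(4\delta,6\delta)$, then
$h(Y)w=0$. Thus $1-ww^*\ne0$. Every member of $\cN$ sends $w$ to $1$, and
so annihilates $1-ww^*$.
\end{proof}

\begin{corollary}\label{cor:QD}
Let $q:D\to Q$ be a surjective $*$-homomorphism onto a quasidiagonal
algebra. If $q$ annihilates no nonzero projection of $D\otimes\BB$, then
$D$ is quasidiagonal.
\end{corollary}

\begin{proof}
Let $\cN$ consist of the compositions of $q$ with faithful separable
representations of $Q$ whose images contain no nonzero compact operator.
Given $F$ and $\delta$, choose a u.c.p.\ map $\varphi$ into a matrix
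algebra with $\norm{\varphi(a)}\ge\norm a-\delta$ on $F$. By
Proposition~\ref{prop:alternative}, we may apply
Proposition~\ref{prop:path} to $\varphi$.

The resulting representation $\nu$ is quasidiagonal
\cite[Theorem~7.2.5]{BO}. Choose a finite-rank projection $R\le e$ that
commutes with $\nu(F)$ up to $\delta$ and whose range contains the ranges
of $e(P_0-e)$ and $eV$. Then $e-R\le P_0$. The projection $P_0-e+R$ has
finite rank, contains $VX$ in its range, and commutes with $\pi(F)$ up to
$2\delta$. Compression to it is almost multiplicative and almost isometric
on $F$. This is Voiculescu's criterion for quasidiagonality.
\end{proof}

\section{A quasidiagonal algebra detecting the projection}

The coefficient algebra $\BB$ is infinite, so a proper isometry in
$D\otimes\BB$ says nothing about $D$. We use a different obstruction.

\begin{lemma}\label{lem:rigid}
There is a separable unital $C^*$-algebra $T$ admitting no sequence of
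completely positive contractions
\[
T\xrightarrow{\ \theta_n\ }M_{k_n}\longrightarrow\B(H_n),
\qquad H_n\ne0,
\]
whose composites $\psi_n$ are asymptotically multiplicative and satisfy
$\norm{\psi_n(1)-1}\to0$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a countable dense subgroup of $\mathrm{SO}(5)$ with
property~$(T)$ \cite[Section~6.4]{BHV}, and let $\sigma$ be its defining
representation on $\C^5$. Let $v$, acting on $H$, be a countably infinite
multiple of $\bigoplus_{j\ge0}\sigma^{\otimes j}$. Choose an isometry
$V_0$ of $H$ into the invariant vectors, and an isometry
$V=(V_1,\dots,V_5):H\otimes\C^5\to H$ intertwining $v\otimes\sigma$ with
$v$. Put $T=C^*(v(\Lambda),V_0,\dots,V_5)$.

Suppose that the maps exist. By Stinespring's theorem, $\psi_n$ is, up to
an error tending to zero, the compression of a representation $\rho_n$ to
a nonzero projection $P_n$ that asymptotically commutes with $\rho_n(T)$.
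For a finite-dimensional unitary representation $\tau$ of $\Lambda$, let
$q_{n,\tau}$ project onto the invariant vectors of
$\rho_n(v)\otimes\tau$, and put
\[
m_n(\tau)=\norm{q_{n,\tau}(P_n\otimes1)}.
\]
Fix a finite symmetric generating set $\Sigma\ni1$. By property~$(T)$,
powers of the average over $\Sigma$ converge to $q_{n,\tau}$ uniformly in
$n$ and $\tau$. Hence $[q_{n,\tau},P_n\otimes1]\to0$, and the distance
from $m_n(\tau)$ to $\{0,1\}$ tends to zero, uniformly in $\tau$.

The isometry $\rho_n(V_0)$ shows that $m_n(1)\to1$. The isometry
$\rho_n(V)\otimes1$ shows that
$m_n(\sigma\otimes\tau)\le m_n(\tau)+o(1)$, again uniformly. For large $n$
it follows that $m_n(\sigma\otimes\tau)>1/2$ implies $m_n(\tau)>1/2$. If
$\tau$ is an irreducible constituent of $\bar\sigma^{\otimes j}$, then
$\sigma^{\otimes j}\otimes\tau$ contains the trivial representation.
Applying the implication $j$ times gives $m_n(\tau)>1/2$. Therefore
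$m_n(\tau)\to1$ uniformly over all these constituents. Since the second
map in the factorization is completely contractive,
\[
\norm[\Big]{\frac1{|\Sigma|}\sum_{s\in\Sigma}
\theta_n(v_s)\otimes\tau_s}\longrightarrow1
\]
with the same uniformity.

There are consequently unit vectors
$\zeta,\zeta'\in\C^{k_n}\otimes H_\tau$ with
$(\theta_n(v_s)\otimes\tau_s)\zeta=\zeta'+o(1)$ for $s\in\Sigma$. Let
$\varrho,\varrho'$ be their reduced density matrices on $H_\tau$. The
reduced matrix of $(\theta_n(v_s)\otimes\tau_s)\zeta$ is dominated by
$\tau_s\varrho\tau_s^*$ and has trace $1-o(1)$. Thus
$\norm{\tau_s\varrho\tau_s^*-\varrho'}_1=o(1)$ for all $s\in\Sigma$,
including $s=1$. By the Powers--St\o rmer inequality, $\varrho^{1/2}$ is
almost invariant under conjugation in Hilbert--Schmidt norm.

Fix a sufficiently large $n$. Property~$(T)$ and Schur's lemma put
$\varrho^{1/2}$ within $1/2$ of the scalars. Its rank is at most $k_n$,
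so its squared distance from the scalars is at least $1-k_n/\dim\tau$.
Hence $\dim\tau\le2k_n$ for every constituent $\tau$. This is impossible:
the tensor powers of $\bar\sigma$ contain irreducible representations of
$\mathrm{SO}(5)$ of unbounded dimension, and these remain irreducible on
$\Lambda$.
\end{proof}

\begin{proposition}\label{prop:cone}
If $A$ fails condition~\textup{(b)} of Theorem~\ref{thm:main}, then
$A\tmax B$ is not quasidiagonal for some unital quasidiagonal $B$.
\end{proposition}

\begin{proof}
Let $C\subset\BB$ and $p\ne0$ witness the failure. Take $T$ from
Lemma~\ref{lem:rigid}, and embed $C_1=C\otimes T$ unitally in a second
copy $N$ of $\B(\ell^2)$. The image $p_1$ of $p$ in
$(A\tmax C_1)\otimes\BB$ is nonzero, because a state of $T$ gives a
u.c.p.\ retraction $C_1\to C$. Arveson's theorem extends $C\to N$ to a
u.c.p.\ map $\BB\to N$. Hence $A\tmax C_1\to A\tmax N$ annihilates $p_1$.
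Define
\[
B=\{f\in C([0,1],N):f(0)\in C_1,\ f(1)\in\C1\},
\qquad D=A\tmax B.
\]
The algebra $B$ lies in a unitized cone, so it is quasidiagonal
\cite{Voiculescu}.

Write $t\in D$ for the central element given by the coordinate function.
The map $y\mapsto(1-t)y$ induces a completely positive contraction
$\alpha:A\tmax C_1\to D$, with
\[
\alpha(x)\alpha(y)=(1-t)\alpha(xy).
\]
The map $t\alpha$ factors through $A\tmax N$, since $y\mapsto t(1-t)y$
sends all of $N$ into $B$. Thus $\tilde p=(\alpha\otimes\id)(p_1)$
satisfies $(t\otimes1)\tilde p=0$. It is therefore a projection, and
evaluation at zero shows that it is nonzero. It commutes with
$\alpha(T)\otimes1$, and $y\mapsto(\alpha(y)\otimes1)\tilde p$ is a unital
$*$-homomorphism from $T$ to the corner determined by $\tilde p$.

Suppose that $D$ is quasidiagonal. Choose a separable unital subalgebra
$D_0\supset\alpha(T)$ with $\tilde p\in D_0\otimes\BB$. Compressing a
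faithful quasidiagonal representation gives u.c.p.\ maps
$\varphi_n:D_0\to M_{k_n}$ such that $\varphi_n\otimes\id$ is
asymptotically multiplicative and asymptotically isometric on
$D_0\otimes\BB$. There are thus nonzero projections $p_n$ with
$\norm{p_n-(\varphi_n\otimes\id)(\tilde p)}\to0$. The maps
\[
y\longmapsto p_n\bigl(\varphi_n(\alpha(y))\otimes1\bigr)p_n
\qquad(y\in T),
\]
acting on the ranges of the $p_n$, contradict Lemma~\ref{lem:rigid}.
\end{proof}

\section{The maximal tensor products}

It suffices to prove quasidiagonality of $A\tmax B$ for separable unital
$B$. Indeed, $A\tmax B$ is an ideal in $A\tmax B^+$. Also, the maximal
norm of an algebraic tensor is the infimum of its maximal norms over
separable subalgebras of $B$. Since $A$ is separable, iteration shows that
each separable subalgebra of $B$ lies in a separable $B_0$ for which
$A\tmax B_0\to A\tmax B$ is injective.

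\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition~(a) is necessary because $\MM$ is quasidiagonal, and
condition~(b) is necessary by Proposition~\ref{prop:cone}.

Assume both conditions, and let $B$ be separable, unital and
quasidiagonal. Embed $B$ unitally in $\BB$ so that a strictly increasing
sequence of finite-rank projections $R_n\to1$ asymptotically commutes
with it. Let $Q$ be the image of $A\tmax B$ in $A\tmax\BB$. The u.c.p.\
map
\[
\Phi_m:\BB\longrightarrow\prod_{n\ge m}R_n\BB R_n,
\qquad x\longmapsto(R_nxR_n)_{n\ge m},
\]
takes values in a direct summand of $\MM$. A weak limit along a free
ultrafilter gives it a u.c.p.\ left inverse. The maps $\id\tmax\Phi_m$ are
therefore isometric and completely positive, and they are asymptotically
multiplicative on $Q$. By (a) and Voiculescu's criterion, $Q$ is
quasidiagonal. Condition~(b) and Corollary~\ref{cor:QD} give the same
conclusion for $A\tmax B$.

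If $A$ has the local lifting property, Kirchberg's theorem gives
$A\tmax\BB=A\otimes\BB$ and $A\tmax\MM=A\otimes\MM$
\cite[Chapter~13]{BO}. The last assertion follows, since minimal tensor
products preserve quasidiagonality.
\end{proof}

\begin{proof}[Proof of the equivalence in Theorem~\ref{thm:groups}]
Suppose that the regular representation $\lambda$ annihilates a nonzero
projection $p$. The diagonal map
\[
\Delta:C^*(G)\longrightarrow C^*(G)\tmax C_r^*(G),
\qquad g\longmapsto g\otimes\lambda_g,
\]
is injective. To see this, take a faithful representation $\pi$ of
$C^*(G)$ on $H$. Let the two factors act on $H\otimes\ell^2(G)$ by
$\pi\otimes\rho$ and $1\otimes\lambda$, where $\rho$ is the right regular
representation. The diagonal action on $H\otimes\delta_1$ is $\pi$.

By exactness there are unital inclusions
$C_r^*(G)\subset\mathcal O_2\subset\BB$ \cite{KP}. Since $\mathcal O_2$ is
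nuclear, the map from $C^*(G)\tmax C_r^*(G)$ to $C^*(G)\tmax\BB$ factors
through the minimal tensor product. By Fell absorption, its composition
with $\Delta$ factors through $\lambda$. It therefore annihilates the
nonzero projection $(\Delta\otimes\id)(p)$. Theorem~\ref{thm:main} shows
that (i) fails.

Conversely, assume (ii). If $G$ is residually finite, $\lambda$ factors
through the residually finite-dimensional algebra generated by the regular
representations of its finite quotients, as in
\cite[Proposition~3.2]{Moradi}. Corollary~\ref{cor:QD} then shows that
$C^*(G)$ is quasidiagonal. Under either hypothesis, therefore,
$C^*(G)\otimes B$ is quasidiagonal for separable unital quasidiagonal $B$.

Suppose that $C^*(G)\tmax B\to C^*(G)\otimes B$ annihilates a projection
$p$. Represent $C^*(G)\tmax B$ faithfully on a separable space $H$ by
commuting representations $u$ and $\theta$, and define
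\[
\Psi:C^*(G)\tmax B\longrightarrow C^*(G)\otimes\B(H),
\qquad g\otimes b\longmapsto g\otimes u_g\theta(b).
\]
Evaluation at the trivial representation shows that $\Psi$ is injective.
The unitary $\delta_g\otimes\xi\mapsto\delta_g\otimes u_g\xi$ identifies
$(\lambda\otimes\id)\Psi$ with $\lambda\otimes\theta$, which factors
through $C^*(G)\otimes B$. Hence $\lambda$ annihilates the projection
\[
(\Psi\otimes\id)(p)\in C^*(G)\otimes\B(H\otimes\ell^2).
\]
By (ii), $p=0$. Corollary~\ref{cor:QD} now gives (i).
\end{proof}

\begin{remark}\label{rem:examples}
Condition~(ii) fails if $G$ has an infinite subgroup with property~$(T)$.
It holds if $G$ has representations $\sigma$ with arbitrarily almost
invariant unit vectors, each having a tensor power weakly contained in
$\lambda$. Indeed, approximate a given projection $p$ by a finite sum. If
$\xi$ is sufficiently invariant for $\sigma$, compression to
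$H_\pi\otimes\xi$ shows that $\pi\otimes\sigma$ cannot annihilate $p$
unless $\pi$ does, for every $\pi$. Iteration and Fell absorption give
(ii).

Such representations arise from the functions $e^{-s\psi}$, $s\to0$,
whenever $\psi$ is conditionally negative definite and
$\sum_ge^{-c\psi(g)}<\infty$ for some $c$. This covers cocompactly
cubulated groups and discrete subgroups of $\mathrm{SO}(n,1)$ and
$\mathrm{SU}(n,1)$. The representations can also be pulled back along a
quotient map with amenable kernel, which covers
$\Z^2\rtimes\mathrm{SL}_2(\Z)$.
\end{remark}

\section{Symmetric powers and a proper algebra}

Throughout this section, $G$ is a countable group such that no nonzero
projection of $C^*(G)\otimes\BB$ is annihilated by all separable mixing
representations. We write $g$ also for the unitary by which $g\in G$ acts.
Actions on graded spaces preserve the grading.

\begin{lemma}\label{lem:Fredholm}
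For every finite $\Sigma\subset G$ and $\delta>0$, there are a separable
graded unitary representation $\cH=\cH_+\oplus\cH_-$ and a norm-continuous
path $(F_t)_{0\le t\le1}$ of odd self-adjoint contractions with the
following properties.
\begin{enumerate}
\item $F_t^2-1$ has finite rank, and $\norm{[F_t,g]}\le\delta$ for
$g\in\Sigma$.
\item $F_1^2=1-\zeta\zeta^*$ for an invariant unit vector
$\zeta\in\cH_+$.
\item $1-a-b\le2F_0^2$, where $a$ and $b$ are finite-rank projections,
the range of $a$ lies in a mixing subrepresentation of $\cH_+$, and the
range of $b$ lies in $\cH_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Propositions~\ref{prop:alternative} and~\ref{prop:path} to the
trivial representation, with $\cN$ the class of separable mixing
representations. We obtain almost invariant projections $P_t$ on a space
$H$, such that $P_1=e$ has mixing range and the range of $P_0$ contains an
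almost invariant unit vector. Add a trivial summand to $H$, and extend the
path by rotating this vector into that summand. We may thus assume that
\[
P_0=P+\xi\xi^*,\qquad \xi\text{ is invariant},\qquad
\norm{[P_t,g]}\le\delta/2\quad(g\in\Sigma).
\]

Let $s$ be the unilateral shift on $\ell^2$ and $d=1-ss^*$. For a
projection $Q$ on $H$, the operator $U_Q=Q\otimes s+(1-Q)\otimes1$ is an
isometry with defect $Q\otimes d$. Put $T_Q=U_e^*U_Q$. Then
\begin{equation}\label{eq:defects}
1-T_Q^*T_Q=(1-Q)e(1-Q)\otimes d,
\qquad
1-T_QT_Q^*=(1-e)Q(1-e)\otimes d.
\end{equation}
Both defects have finite rank if $Q-e$ does. Let
$\zeta=\xi\otimes\delta_0$. The contractions $T_{P_t}U_{\xi\xi^*}^*$ join
$T_P(1-\zeta\zeta^*)$ to the coisometry $U_{\xi\xi^*}^*$, whose kernel is
$\C\zeta$. Precede this path by the segment from $T_P$ to
$T_P(1-\zeta\zeta^*)$. Regard the resulting contractions as maps between
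two copies $\cH_\pm$ of $H\otimes\ell^2$, and let $F_t$ be the associated
odd self-adjoint operators. This gives (1) and (2).

Let $a$ project onto $e(1-P)H\otimes\delta_0\subset\cH_+$, and let $b$
project onto $(1-e)PH\otimes\delta_0\subset\cH_-$. By \eqref{eq:defects},
$T_PT_P^*\ge1-b$ on $\cH_-$. For $\chi\in H$,
\[
\norm{\chi-e(1-P)\chi}^2
\le2\norm{P\chi}^2+2\norm{(1-e)(1-P)\chi}^2
=2\norm{T_P(\chi\otimes\delta_0)}^2.
\]
Together with \eqref{eq:defects}, this gives $1-a\le2T_P^*T_P$ on
$\cH_+$, and proves (3).
\end{proof}

For a homogeneous operator $x$ on $\cH$, let $x^{(k)}$ be the sum of its
$k$ copies on the graded tensor power $\cH^{\otimes k}$. Odd operators in
different factors anticommute. Consequently,
\begin{equation}\label{eq:second}
(x^{(k)})^2=(x^2)^{(k)}\quad(x\text{ odd}),
\qquad
[x^{(k)},y^{(k)}]=[x,y]^{(k)}\quad(y\text{ even}).
\end{equation}
On even operators, $y\mapsto y^{(k)}$ preserves order and sends $1$ to
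$k$. We restrict all these operators to the graded symmetric power
\[
\cF_k=\bigoplus_{j=0}^k\mathrm{Sym}^{k-j}(\cH_+)\otimes\Lambda^j(\cH_-),
\]
on which $G$ acts diagonally. Antisymmetry in $\cH_-$ gives
\begin{equation}\label{eq:Pauli}
b^{(k)}\le\rank b.
\end{equation}
Let $e_k$ be the projection onto the odd part of $\cF_k$, and write
$\cK_k$ for the compact operators on $\cF_k$.

A $G$-algebra is \emph{proper} if $C_0(\Omega)$ maps equivariantly and
nondegenerately to its central multipliers, for some locally compact
proper $G$-space $\Omega$.

\begin{proposition}\label{prop:proper}
For every finite $\Sigma\subset G$ and $\delta_1>0$, one can choose $\cH$
and projections $P_k\in e_k+\cK_k$, $k\ge2$, with the following
properties.
\begin{enumerate}
\item A path of projections in $e_k+\cK_k$, all commuting with $\Sigma$ up
to $\delta_1$, joins $P_k$ to $e_k+Q_k$. Here $Q_k$ projects onto an even
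invariant unit vector.
\item The class of $(P_k-e_k)_k$ lies in a separable proper
$G$-subalgebra $\cP$ of $\prod\cK_k/\bigoplus\cK_k$ that is stable under
multiplication by $(e_k)_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:Fredholm} with a small $\delta$, to be specified
below. Write $a_g=gag^{-1}$, and enumerate $G$.

\emph{The operators.}
Fix $k$. Let $u$ run through an even approximate unit of $\cK(\cH)$ that
fixes $\zeta$ and is quasicentral for $G$ and the $F_t$. Put
\[
M=1+k(1-u),\qquad D_t=\tfrac12(MF_t+F_tM).
\]
Since $F_t^2-1$ and $a_g$ are compact, we have in norm, uniformly in $t$,
\begin{gather*}
D_t^2=F_t^2+M^2-1+o(1),\qquad [D_t,a_g]=[F_t,a_g]+o(1),\\
gD_tg^{-1}-D_t=(gF_tg^{-1}-F_t)M+o(1).
\end{gather*}
We can therefore choose $u$, depending on $k$, so that
\begin{equation}\label{eq:relative}
D_t^2\ge F_t^2-1/k,\qquad
(gD_tg^{-1}-D_t)^2\le2\delta^2(1+D_t^2)\quad(g\in\Sigma),
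\end{equation}
and $\norm{[D_0,a_g]}\le2$ for the first $k$ elements $g$ of $G$. Define
\[
\cD_{k,t}=k^{-1/2}D_t^{(k)}.
\]
The operator $D_t^2-(k+1)^2$ is compact, so $D_t^2\ge k(1-c)$ for an even
finite-rank projection $c$. By \eqref{eq:second},
$\cD_{k,t}^2\ge(1-c)^{(k)}\ge1-c^{\otimes k}$. Thus the spectral
projection of $\cD_{k,t}$ for $(-1,1)$ has finite rank.

Fix a continuous function $w:\mathbb R\to\mathbb T$ with
$w(-x)=\overline{w(x)}$, $w(0)=-1$, and $w(x)=1$ for $|x|\ge1/4$. Let
$\Gamma=1-2e_k$. For an odd self-adjoint $\cD$, the operator
$\Gamma w(\cD)$ is a self-adjoint unitary. Hence
\begin{equation}\label{eq:P}
P(\cD)=\tfrac12(1-\Gamma w(\cD))=e_k+\tfrac12\Gamma(1-w(\cD))
\end{equation}
is a projection. We have $P(\cD_{k,t})\in e_k+\cK_k$. Put
$P_k=P(\cD_{k,0})$.

\emph{Uniform almost invariance.}
For $g\in\Sigma$, the error $gD_tg^{-1}-D_t$ is odd. Equations
\eqref{eq:second} and \eqref{eq:relative} therefore give
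\begin{equation}\label{eq:uniform}
(g\cD_{k,t}g^{-1}-\cD_{k,t})^2\le2\delta^2(1+\cD_{k,t}^2),
\end{equation}
with a constant independent of $k$. By the resolvent identity,
$(\cD_{k,t}\pm i)^{-1}$ commutes with $g$ up to $\sqrt2\delta$.

At the endpoint, $D_1\zeta=0$ and $D_1^2\ge\frac12(1-\zeta\zeta^*)$. The
error $gD_1g^{-1}-D_1$ also vanishes on $\zeta$, so its square is at most
$6\delta^2D_1^2$. The preceding argument shows that the resolvents of
$r\cD_{k,1}$ commute with $g$ up to $3\delta$ for every $r\ge1$. If $Q_k$
projects onto $\zeta^{\otimes k}$, then $\cD_{k,1}Q_k=0$ and
$\cD_{k,1}^2\ge(1-Q_k)/(2k)$. Thus $P(r\cD_{k,1})=e_k+Q_k$ for large $r$.

The function $w$ is a uniform limit of polynomials in $(x\pm i)^{-1}$.
Choosing $\delta$ small in terms of $w$ and $\delta_1$ alone, we obtain
(1) by following $P(\cD_{k,t})$ and then $P(r\cD_{k,1})$.

\emph{Concentration on the mixing part.}
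Work in $\prod\B(\cF_k)/\bigoplus\B(\cF_k)$. Let $P$, $e$ and $h_g$ be the
classes of $(P_k)$, $(e_k)$ and $(k^{-1}a_g^{(k)})$. The $h_g$ are
positive contractions permuted by $G$. By \eqref{eq:second}, they commute
with each other, and they commute with $e$. Since $[D_0,a_g]$ is odd, the
same identities give, for large $k$,
\[
\norm{[\cD_{k,0},k^{-1}a_g^{(k)}]}
\le k^{-1}\norm{[D_0,a_g]}\le2/k.
\]
Passing through resolvents, we see that every $h_g$ commutes with $P$,
and hence with all its translates.

Property~(3) of Lemma~\ref{lem:Fredholm}, together with \eqref{eq:Pauli}
and \eqref{eq:relative}, gives
\[
1-k^{-1}a^{(k)}\le2\cD_{k,0}^2+\frac{\rank b+2}{k}.
\]
Multiply on the right by $1-w(\cD_{k,0})$ and on the left by its adjoint.
On the support of $1-w$ we have $2x^2\le1/8$. By \eqref{eq:P}, the
resulting inequality in the quotient is $(7/8-h_1)(P-e)^2\le0$. Its
factors commute, so
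\begin{equation}\label{eq:concentration}
(7/8-h_1)_+(P-e)=0.
\end{equation}

\emph{Properness.}
Let $\mathfrak A$ be the unital algebra generated by $e$, the $h_g$, and
the translates of $P$. Let $\cP$ be its ideal generated by the translates
of $P-e$. This is a separable $G$-subalgebra of
$\prod\cK_k/\bigoplus\cK_k$, stable under multiplication by $e$. The
algebra $C^*(1,h_g:g\in G)$ is central in $\mathfrak A$. In its spectrum,
put
\[
U=\{\omega:\omega(h_1)>3/4\},\qquad\Omega=\bigcup_{g\in G}gU.
\]
By \eqref{eq:concentration}, $C_0(\Omega)$ acts nondegenerately on $\cP$.
If $U\cap gU\ne\varnothing$, then
\[
3/2<\norm{h_1+h_g}\le\norm{a+a_g}\le1+\norm{aga}.
\]
Since $a$ has finite rank and its range lies in a mixing representation,
this holds for only finitely many $g$. Each compact subset of $\Omega$ is
covered by finitely many translates of $U$. Hence the action on $\Omega$
is proper, which proves (2).
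\end{proof}

\section{The assembly map}\label{sec:assembly}

Let $\rtimes$ denote either the full or the reduced crossed product, with
the choice fixed throughout. A separable $G$-algebra $B$ is \emph{weakly
contractible} if $KK^F(B,B)=0$ for every finite subgroup $F\subset G$.
This property passes to suspensions and to maximal tensor products with
separable $G$-algebras, because these operations are functors on $KK^F$.
We use two standard facts.
\begin{enumerate}
\item[(A)] Weakly contractible algebras satisfy
$K_*^{\mathrm{top}}(G;B)=0$. The assembly map for $\rtimes$ is bijective
for all separable coefficients if and only if $K_*(B\rtimes G)=0$ for all
weakly contractible $B$ \cite[Sections~4 and~5]{MN}.
\item[(B)] For a separable proper $G$-algebra, the full and reduced
crossed products coincide, and the assembly map is bijective
\cite[Theorem~13.1]{GHT}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:BC}]
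Suppose first that a nonzero projection $p$ is annihilated by all
separable mixing representations. Choose a faithful separable
representation $\pi$ of $C^*(G)$, and take the image of $p$ under the map
induced by $g\mapsto g\otimes\pi(g)$. This is a projection in
$C^*(G)\otimes\B(H_\pi\otimes\ell^2)$ that survives in the trivial
representation. A mixing representation is a direct sum of separable
ones, and remains mixing after tensoring with $\pi$. Thus (2) holds.

Otherwise Proposition~\ref{prop:proper} is available. Let $B$ be weakly
contractible and $z\in K_0(B\rtimes G)$. By (A) and suspension, it
suffices to show that $z=0$. Write $z=[q]-[q_0]$, where $q$ is a
projection in $M_n((B\rtimes G)^+)$ and $q_0$ is its scalar part.

We first pair $z$ with almost invariant projections. Let $J$ be a
$G$-algebra with an invariant multiplier projection $e$. Formally adjoin
$e$ and $1-e$, obtaining an equivariantly split extension $\tilde J$ of
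$\C^2$ by $J$. Approximation of $q$ by a finite sum gives a finite
$\Sigma\subset G$ and $\delta_1>0$, depending only on $q$, with the
following property. Whenever $P\in e+J$ is a projection with
$\norm{g(P)-P}\le\delta_1$ on $\Sigma$, we have $\norm{[q,P]}<1/10$ in
$M_n((B^+\tmax\tilde J)\rtimes G)$. With $\chi$ the characteristic
function of $[1/2,\infty)$, set
\[
\langle z,P\rangle=[\chi(PqP)]-[q_0P]-[qe]+[q_0e].
\]
This class vanishes under both $B^+\to\C$ and $\tilde J\to\C^2$. By split
exactness it belongs to $K_0((B\tmax J)\rtimes G)$. It is natural in
$(J,e)$ and constant along paths of such projections.

Apply Proposition~\ref{prop:proper} to $\Sigma$ and $\delta_1$. Its first
assertion gives
\begin{equation}\label{eq:identity}
\langle z,P_k\rangle=[qQ_k]-[q_0Q_k]
\in K_0((B\otimes\cK_k)\rtimes G).
\end{equation}
The right side is the image of $z$ under the equivariant corner embedding
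$x\mapsto x\otimes Q_k$. This embedding induces an isomorphism on the
$K$-theory of crossed products.

Let $J\subset\prod\cK_k$ be the inverse image of $\cP$, with $e=(e_k)$ and
$P=(P_k)$. The sequence
\begin{equation}\label{eq:exact}
0\longrightarrow\bigoplus_k\bigl((B\otimes\cK_k)\rtimes G\bigr)
\longrightarrow(B\tmax J)\rtimes G
\longrightarrow(B\tmax\cP)\rtimes G\longrightarrow0
\end{equation}
is exact. For full crossed products this is automatic. For reduced crossed
products, the quotient of the middle term by the first is a completion
between the full and reduced crossed products of $B\tmax\cP$. These
coincide by (B), so exactness of $G$ is not required.

The algebra $B\tmax\cP$ is proper and weakly contractible. By (A) and (B),
the last term of \eqref{eq:exact} has zero $K$-theory. Hence
$\langle z,P\rangle$ comes from the algebraic direct sum
$\bigoplus_kK_0((B\otimes\cK_k)\rtimes G)$. Its evaluations
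$\langle z,P_k\rangle$ vanish for all large $k$. By \eqref{eq:identity},
$z=0$.

Both the full and the reduced assembly maps are therefore bijective, which
is (1).
\end{proof}

The regular representation is mixing. Condition~(ii) of
Theorem~\ref{thm:groups} thus excludes alternative~(2) of
Theorem~\ref{thm:BC}, and the proof of Theorem~\ref{thm:groups} is also
complete.

\begin{remark}
If $G$ has the Haagerup property, some mixing representation weakly
contains the trivial one. Its tensor product with a faithful
representation of $C^*(G)$ is faithful and mixing, so alternative~(2) is
impossible. This recovers the isomorphism theorem of \cite{HK} for
discrete groups, which was not used above. The example
$\Z^2\rtimes\mathrm{SL}_2(\Z)$ in Remark~\ref{rem:examples} shows that
alternative~(2) can also fail without the Haagerup property.
\end{remark}

\begin{remark}
Proposition~\ref{prop:alternative} gives no control over the $K$-theory
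class of the projection. Accordingly, we do not claim that the two
alternatives in Theorem~\ref{thm:BC} are mutually exclusive, or that the
Baum--Connes conjecture implies the conditions of
Theorem~\ref{thm:groups}.
\end{remark}

\end{document}
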